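\documentclass{article}

\title{Scaling of Percolation on Mated-CRT Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tM}{\widetilde M}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\area}{area}

\begin{document}

\maketitle
\begin{abstract}
  We prove Cardy's formula for critical site percolation on the mated-CRT
  map, for every $\gamma\in(0,2)$. The result is quenched: given the map,
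  the crossing probabilities converge to those of the triangular lattice,
  computed in the conformal structure of the associated quantum surface. It
  follows that the Cardy embedding of the map converges to
  $\gamma$-Liouville quantum gravity. This was previously known for uniform
  triangulations, where $\gamma=\sqrt{8/3}$. The proof combines an
  orthogonality relation for percolation interfaces, recently found for
  Voronoi percolation, with the fact that a quantum surface has no
  preferred conformal coordinate.
\end{abstract}

\section{Introduction}

The study of Cardy's formula on random planar maps began with Angel
\cite{An}, who found the scaling limits of crossing probabilities in the
half plane UIPT and in Boltzmann triangulations. His formulas extend to
other uniform maps and other types of percolation \cite{AC,Ri}, and Gwynne
and Miller \cite{GM} obtained the limit of a whole interface. All of these
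results are annealed. They average over the map, and they use the fact that
exploring an interface in a uniform map leaves a uniform map behind.

The motivation given in \cite{An} is the connection between random maps and
Euclidean lattices that is expressed by the KPZ relation \cite{KPZ}. Behind
that relation is a stronger prediction. A large random map should carry a
conformal structure, in which its vertices are distributed as a
$\gamma$-Liouville quantum gravity (LQG) measure, with $\gamma$ depending
on the law of the map. Percolation on one fixed typical map should then
look, in that structure, like Euclidean percolation, whatever the value of
$\gamma$. In particular it should satisfy Cardy's formula, which Smirnov
\cite{Sm} proved for the triangular lattice.

Holden and Sun \cite{HS} confirmed this prediction for uniform
triangulations, where $\gamma=\sqrt{8/3}$. Their proof rests on the exact
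solvability of percolation on those maps, and is hard to adapt to maps that
are not uniform (see the discussion in \cite{Ho}). For other values of
$\gamma$ the conformal structure has been recovered from the random walk or
from circle packings: for mated-CRT maps in \cite{GMS1}, and for
tree-weighted maps in \cite{Ho,HY}. As far as we know, the scaling limit of
Bernoulli percolation has not been identified on any map with
$\gamma\ne\sqrt{8/3}$.

\medskip

In this paper we consider the mated-CRT maps. These are random
triangulations built from a planar Brownian motion, and there is one for
each $\gamma\in(0,2)$. The main result, Theorem~\ref{T:main}, implies that
in a large disc with four marked boundary points
\[
  \P(\text{black crossing}\mid\text{map}) \longrightarrow
  \frac{\int_0^x (y(1-y))^{-2/3}\,dy}{\int_0^1 (y(1-y))^{-2/3}\,dy}
\]
in probability, where $x$ is the cross-ratio of the four points on the
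quantum surface. The theorem also identifies the limit of Smirnov's
functions inside the disc. Hence the Cardy embedding of the map converges
to $\gamma$-LQG (Corollaries~\ref{C:embed} and \ref{C:finite}).

Our starting point is the recent proof by OpenAI \cite{OA} of Cardy's
formula for Poisson--Voronoi percolation. From that paper we take an
orthogonality relation which holds in any triangulation, the cycles called
rims, the splitting of the displacement along a rim into two parts $U$ and
$Q$, and the idea that stationarity makes the sum of $Q$ around a large
rim small. The part $Q$ measures the failure of triangles to be
equilateral, an obstruction that was isolated by Beffara \cite{Be}. As in
\cite{OA}, the goal is to show that $Q$ is proportional to the
displacement along open arcs as well, after which holomorphy follows from
orthogonality.

The proof in \cite{OA} uses the known crossing and arm estimates for
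Voronoi percolation, and a long construction that transports closed sums
to open arcs. We replace both. First, we derive crossing estimates from the
orthogonality relation and a bound on Dirichlet energy. Such a link was
conjectured by Benjamini \cite{Bj}; see also \cite{Pe}. Second, we use that
a conformal image of a quantum surface is locally again a quantum surface.
(Conformal changes of a random geometry were used earlier for Voronoi
percolation in \cite{BS}.) The sum of $Q$ around a rim is therefore small
in every conformal coordinate. This determines the Cauchy transform of $Q$,
and so determines $Q$ up to a constant factor.

The second step uses the exact relation between the mated-CRT map and LQG.
We do not treat other maps, such as tree-weighted ones, and we do not
address the convergence of interfaces to SLE$_6$.

\medskip

Section~\ref{sec:background} defines the maps, states the results and
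proves the orthogonality relation. Section~\ref{sec:sums} derives three
properties of the maps, which are all that is used later.
Section~\ref{sec:plane} contains the crossing estimates and the scaling
limit of $Q$. Section~\ref{sec:disc} deals with crossing probabilities in a
disc.

\section{Background} \label{sec:background}

\subsection{Mated-CRT maps in the plane}

Fix $\gamma\in(0,2)$, and let $(\mathsf L,\mathsf R)$ be a two-sided planar
Brownian motion with correlation $-\cos(\pi\gamma^2/4)$. The map $G_\eps$
has vertex set $\Z$, where $k$ stands for the interval
$I_k=[\eps(k-1),\eps k]$. Consecutive integers are joined by an edge. If
$l>k+1$, then $k$ and $l$ are joined by an arc below the real line when
\[
  \max\Big(\inf_{I_k}\mathsf L,\ \inf_{I_l}\mathsf L\Big) \le
  \inf_{[\eps k,\eps(l-1)]}\mathsf L ,
\]
and by an arc above it when the same holds for $\mathsf R$. The result is a
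triangulation of the plane without self-loops, whose law does not depend on
$\eps$. We use the following known facts.

\begin{description}
\item[Mating of trees \cite{DMS}.] The Brownian motion encodes a
  $\gamma$-quantum cone $h$, taken in the circle average embedding, and an
  independent space-filling SLE$_{16/\gamma^2}$ curve $\eta$, parametrized
  by the LQG measure $\mu_h$ with $\eta(0)=0$. Two vertices are adjacent
  when their \emph{cells} $\eta(I_k)$ share a boundary arc. Shifting time,
  or adding a constant to $h$, preserves the law of $(h,\eta)$ up to a
  similarity of the plane. In the unit disc, $h$ is a whole-plane Gaussian
  free field (GFF) plus $-\gamma\log|z|$.

\item[Stationarity \cite{GMS1,GMS2}.] Replace $h$ by the $0$-quantum cone,
  which is a whole-plane GFF in the unit disc, and shift the intervals by a
  uniform multiple of $\eps$ in $[0,\eps]$. Call the resulting
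  configuration of cells $\cH_\eps$. It has the law of $\cH_1/R_\eps$ for
  some random $R_\eps\to\infty$. The configuration $\cH_1$ is translation
  invariant modulo scaling. This is proved at the level of $(h,\eta)$, so
  the cells may carry their end-points and the planar structure. The cells
  are ergodic modulo scaling, and if $H_0$ is the cell containing $0$ then
  \[
    \mathsf e(\cH_1) = \deg(H_0)\,\diam(H_0)^2/\area(H_0)
  \]
  has finite mean.

\item[Locality \cite{MS,GMS3}.] The curve $\eta$ is built from the flow
  lines of a whole-plane GFF $h^{IG}$, defined modulo $2\pi\chi$. The
  unparametrized segments of $\eta$ in a region are determined by the flow
  lines, and so by $h^{IG}$, in any neighborhood of its closure. Under a
  conformal map $\varphi$ they become the segments determined by
  $h^{IG}\circ\varphi^{-1}-\chi\arg(\varphi^{-1})'$.
\end{description}

The map that collapses the arc diagram of $(\mathsf L,\mathsf R)$ onto the
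quantum surface is a limit of homeomorphisms. We may therefore draw $G_\eps$
in the plane with each face within distance $\eps$ of its three cells.
Since $\eta$ is continuous and tends to infinity, the faces that meet a
given compact set become uniformly small as $\eps\to0$. Put
$z(k)=\eta(\eps k)$. For a triangle $t$, let $z_t$ be the value of $z$ at
one of its vertices, and let $d_t$ be the diameter of the three values.

\subsection{Discs and the Cardy embedding}

A \emph{marked disc} $M$ is the part of a triangulation bounded by a simple
cycle, with three distinct boundary edges $e_j$, $j\in\Z/3\Z$. These split
the boundary vertices into three arcs, and $A_j$ is the arc opposite to
$e_j$. The inner vertices are colored black or white by independent fair
coins. Consider the simple paths that join the two arcs other than $A_j$,
and whose remaining vertices are black inner vertices. The edge $e_j$ is
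such a path. Let $P_j$ be the one farthest from $e_j$, and let
\[
  F^M_j(v) = \P(\text{$v$ lies on $P_j$ or on the same side of it as $e_j$}).
\]
Here $M$ is fixed and only the colors are random. The \emph{Cardy
embedding} of \cite{HS} sends $v$ to the point of an equilateral triangle
with barycentric coordinates proportional to $F^M_j(v)$.

Let $D$ be a Jordan domain with three marked boundary points $u_j$. Let
$F^D_j$ be the barycentric coordinates of the conformal map from $D$ to an
equilateral triangle that sends the $u_j$ to its corners, with
$F^D_j(u_j)=1$. Extend them continuously to the plane. We write $M_n\to D$
if the boundary cycles converge uniformly to $\partial D$ in suitable
parametrizations, and $e_j\to u_j$.

\begin{thm} \label{T:main}
  Let $\gamma\in(0,2)$. Let $M_n$ be marked discs in $G_{1/n}$, chosen in
  any way that does not depend on the colors. Suppose that $M_n\to D$ in
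  probability, where $D$ is a marked Jordan domain that may be random. Then
  \[
    \max_j \max_{v\in M_n} \big|F^{M_n}_j(v)-F^D_j(z(v))\big| \to 0
    \qquad\text{in probability.}
  \]
\end{thm}

The proof is completed in Section~\ref{ssec:general}. For $v$ on the
boundary, $F_j^{M}(v)$ is a crossing probability. The Schwarz--Christoffel
formula then gives Cardy's formula.

\begin{coro}
  Suppose that four marked boundary points of $M_n$ converge to points
  $a,b,c,d$, in counterclockwise order on $\partial D$. Let $x\in(0,1)$ be
  the image of $b$ under the conformal map to the half plane that sends
  $a,c,d$ to $0,1,\infty$. Given the map, the probability of a black
  crossing from $ab$ to $cd$ converges in probability to
  \[
    \int_0^x (y(1-y))^{-2/3}\,dy \Big/ \int_0^1 (y(1-y))^{-2/3}\,dy .
  \]
\end{coro}

Each cell has LQG mass $1/n$, so we also get the following.

\begin{coro} \label{C:embed}
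  Suppose that $\mu_h(\partial D)=0$, and give each vertex of $M_n$ mass
  $1/n$. The image of this measure under the Cardy embedding converges in
  probability to the image of $\mu_h|_D$ under the conformal map to the
  triangle.
\end{coro}

The discs can be chosen with no reference to the quantum surface. Here is
one example.

\begin{coro} \label{C:finite}
  Let $\gamma\le\sqrt2$, and let $M_n$ be the largest 2-connected block of
  the subgraph of $G_{1/n}$ spanned by $1,\dots,n$. Mark the edges that are
  closest along the outer boundary to the times $0$, $1$ and
  $\operatorname{argmin}_{[0,1]}\mathsf L$. Under the Cardy embedding,
  $M_n$ converges in the sense of Corollary~\ref{C:embed} to the
  $\gamma$-LQG surface $\eta([0,1])$.
\end{coro}

\begin{proof}
  For these $\gamma$ the set $\eta([0,1])$ is a closed Jordan domain, whose
  boundary has $\mu_h$-measure 0. That boundary is traced by $\eta$ at the
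  times of the forward and backward running minima of $\mathsf L$ and
  $\mathsf R$ \cite{DMS}. The outer boundary walk of the subgraph visits
  the cells containing these times in the same order, so it converges
  uniformly to $\partial\eta([0,1])$. As the limit is simple, a cut vertex
  can only cut off a part of vanishing diameter. Thus $M_n$ converges to
  the interior of $\eta([0,1])$.
\end{proof}

\subsection{Percolation interfaces and their rims} \label{ssec:rims}

The definitions here, Lemma~\ref{L:rim} and Proposition~\ref{P:orth} are
from \cite{OA}. We include proofs, since our maps have multiple edges.

Let $T$ be a triangulation of the sphere without self-loops, with fair
independent colors, and let $\Gamma$ be the dual graph. We identify an edge
of $T$ with the open dual edge that crosses it. The edges with differently
colored ends form a uniform even subgraph of $\Gamma$, which is a union of
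disjoint \emph{loops}. Write $\P(\ell)$ for the probability that a given
cycle $\ell$ of $\Gamma$ is a loop. A piece of a loop is an
\emph{interface}, and the vertices \emph{adjacent} to it are the ends of
the edges that it crosses.

A \emph{label} is a pair $\lambda=(\ell,C)$, where $C$ is a component of
$\Gamma\setminus\ell$. All vertices of $\ell$ are removed here, so $C$ may
be a single open edge. Functions of the label form a Hilbert space, with
\[
  \langle X,Y\rangle = \sum_\ell \P(\ell)\sum_C X_{\ell,C}\overline{Y_{\ell,C}} .
\]
For an edge $m$ let $H(m)_{\ell,C}=1_{\{m\in C\}}$. Let $m_j(t)$,
$j\in\Z/3\Z$, be the sides of a triangle $t$ in counterclockwise order. With
$\om=e^{2\pi i/3}$, put
\[
  Z_t = \sum_j \om^j H(m_j(t)).
\]
If $\ell$ passes through $t$, and the side $m_j(t)$ that it does not cross
lies in $C$, we call $t$ a \emph{tag} of $\lambda$. In that case
$(Z_t)_\lambda=\om^j$. In all other cases $(Z_t)_\lambda=0$.

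\begin{lemma} \label{L:rim}
  Let $\ell$ be a loop, and suppose that $C$ is not a single edge.
  \begin{enumerate}
  \item[(a)] The uncrossed sides of the tags form a simple monochromatic
    cycle $P$, the \emph{rim}. We orient it with $C$ on the left. The third
    vertices of the tags all lie in one cluster of the other color.
  \item[(b)] There is no \emph{bypass}, that is, no path of the color of
    $P$ that joins two distinct vertices of $P$ through its right side.
  \item[(c)] Let $K$ be any simple monochromatic cycle. The edges of $K$
    whose right-hand triangle has its third vertex in a given cluster of
    the other color all belong to one rim.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Both $C$ and its complement in $\Gamma$ are connected. The edges between
  them therefore form a minimal cut, which is dual to a simple cycle. Each
  is an uncrossed side of a triangle, so its ends have the same color. The
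  vertices of one color adjacent to $\ell$ are connected, which proves (a).
  A bypass would separate two of the third vertices, which proves (b). For
  (c), the edges between two adjacent clusters are crossed by a single
  loop. It lies to the right of $K$, so all triangles to the left of $K$
  are in one component of its complement.
\end{proof}

\begin{prop}[\cite{OA}] \label{P:orth}
  The vectors $Z_t$ are orthogonal, and $\|Z_t\|^2=3/4$.
\end{prop}

\begin{proof}
  The norm is the probability that $t$ is not monochromatic. For the rest,
  put defects at interior points of dual edges $m,m'$, and take a uniform
  subgraph that is odd at the defects and even elsewhere. It consists of
  loops and a path from $m$ to $m'$. A cycle $\ell$ can be one of the loops
  only if the defects lie in one component of $\Gamma\setminus\ell$. In
  that case, adding a fixed path in that component modulo 2 is a bijection
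  with the even subgraphs that contain $\ell$. Thus
  \begin{equation} \label{eq:defects}
    \P_{m,m'}(\text{$\ell$ is a loop}) = \P(\ell)\sum_C H(m)_{\ell,C}H(m')_{\ell,C},
  \end{equation}
  and $\langle H(m),H(m')\rangle$ is the expected number of loops.

  For $t\ne t'$, take a uniform subgraph that is odd at the dual vertices
  $t,t'$. Move the defects onto $m_j(t)$ and $m_k(t')$ by adding two short
  segments, and let $N_{jk}$ be the resulting number of loops. It suffices
  to show that $\sum\om^{j-k}N_{jk}=0$ in each configuration.

  If $t$ or $t'$ has degree 1, then $N_{jk}$ does not depend on the
  corresponding index. Otherwise both have degree 3, and they are joined by
  one path or by three. If there is one, leaving through the sides $j_0$
  and $k_0$, then $N_{jk}$ is a constant plus
  $1_{\{j=j_0\}}+1_{\{k=k_0\}}$. If there are three, then by planarity they
  join side $j$ to side $l-j$ for some $l$, and $N_{jk}$ is a constant plus
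  $1_{\{k=l-j\}}$. The sum vanishes in each case, in the last one because
  $\sum_j\om^{2j}=0$.
\end{proof}

Suppose that numbers $d_{tj}$ with $\sum_j d_{tj}=0$ are attached to the
sides of each triangle. They can be written uniquely as
\[
  d_{tj} = p_t\om^j + q_t\om^{-j},
  \qquad\text{and then}\qquad \sum_j|d_{tj}|^2 = 3(|p_t|^2+|q_t|^2).
\]
Unless stated otherwise, $d_{tj}$ is the increment of $z$ along $m_j(t)$,
taken clockwise around $t$. For a function $g$ on the plane let
\[
  U(g)=\sum_t g(z_t)\,p_tZ_t, \qquad Q(g)=\sum_t g(z_t)\,q_t\overline{Z_t},
  \qquad V(g)=U(g)+Q(g).
\]
We write $Q_\lambda(g)$ or $Q_P(g)$ for the coordinates. For an arc $P'$ of
a rim, $Q_{P'}(g)$ is the sum over the tags along $P'$. Note that $V_P(g)$
is a Riemann sum for $\oint_P g\,dz$. By Proposition~\ref{P:orth},
\begin{equation} \label{eq:bessel}
  \|U(g)\|^2+\|Q(g)\|^2 = \frac14\sum_t |g(z_t)|^2\sum_j|d_{tj}|^2 .
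\end{equation}
In a triangulation of the plane we use only finite loops. Any finite number
of them can be enclosed by a cycle, and the cycle can be joined to a new
vertex to form a sphere. So \eqref{eq:bessel} remains true as an upper
bound.

\section{Sums along interfaces} \label{sec:sums}

Consider a deterministic sequence of triangulations without self-loops,
drawn in the plane, with a point $z(v)$ assigned to each vertex. Call it
\emph{regular} in a connected open set $\Omega$ if the following hold.

\begin{description}
\item[(R1)] The diameters of the faces, and the distances from $z(v)$ to
  $v$, tend to 0 uniformly on compact sets.
\item[(R2)] For some constant $A$, and every continuous $f\ge0$ with
  compact support in $\Omega$, we have
  $\limsup\sum_t f(z_t)d_t^2\le A\int f$.
\item[(R3)] For $w$ in a countable dense subset of $\Omega$, every compact
  $K\subset\Omega\setminus\{w\}$ and every $\delta>0$,
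  \[
    \sum_{\ell\subset K,\ \diam\ell\ge\delta}\P(\ell)
      \sum_C \big|Q_{\ell,C}\big((z-w)^{-2}\big)\big|^2 \to 0 .
  \]
\end{description}

In this section we show that mated-CRT maps are regular. Here the
randomness is that of the map.

\subsection{A spatial average}

\begin{lemma} \label{L:average}
  Let $f\ge0$ be a function of the cell configuration that is invariant
  under dilations, with $\E f(\cH_1)<\infty$. There is a random variable
  $\bar f$ with the same mean such that, for each square $S$,
  \[
    \int_S f(\cH_\eps-z)\,dz \to \area(S)\,\bar f
  \]
  in law, jointly in $S$ and $f$. For $f=\mathsf e$ the limit is a constant.
\end{lemma}

\begin{proof}
  Take a uniform dyadic system of squares, independent of $\cH_1$. By the
  ergodic theorem of \cite[Section 2]{GMS2}, the averages of $f(\cH_1-z)$
  over the dyadic squares containing $0$ converge a.s.\ to a translation
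  invariant limit $\bar f$ with the same mean. This also holds for
  functions that depend on the dyadic system, and $\bar{\mathsf e}$ is
  constant by ergodicity.

  Fix $\delta>0$ and $k$. Call $z$ bad if some dyadic square that contains
  $z$ and meets at least $m$ cells has an average differing from $\bar f$
  by more than $\delta$. The origin is unlikely to be bad when $m$ is
  large. Apply the ergodic theorem to the indicator of the bad points. With
  high probability they fill less than a fraction $4^{-k}$ of each large
  dyadic square containing $0$, so all $4^k$ of its subsquares at depth $k$
  have averages within $\delta$ of $\bar f$. The smallest dyadic square
  containing $0$ and $R_\eps S$ has a size that is tight relative to
  $R_\eps$. Approximate $R_\eps S$ from inside and outside by unions of its
  subsquares.
\end{proof}

The cells of a triangle touch each other, so $\sum d_t^2$ is at most a
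constant times $\sum\deg(H)\diam(H)^2$. Hence $\cH_\eps$ satisfies (R2) in
probability. The next lemma adapts the closed-sum estimate of \cite{OA} to
a setting with no typical cell size.

\begin{lemma} \label{L:closed}
  Let $W(\ell)=\P(\ell)\sum_C|Q_{\ell,C}(1)|^2$. In $\cH_\eps$, for compact
  $K$ and $\delta>0$, the sum of $W(\ell)$ over $\ell\subset K$ with
  $\diam\ell\ge\delta$ tends to 0 in probability.
\end{lemma}

\begin{proof}
  Divide $W(\ell)$ equally among the cells adjacent to $\ell$, and spread
  each share uniformly over its cell. Let $f_N$ be the resulting density at
  the origin from cycles with at most $N$ triangles, and let $f_\infty$ be
  the density from all cycles. These functions are invariant under
  dilations.

  By \eqref{eq:bessel}, for small $\eps$ the integral of $f_N$ over a
  square is at most a constant times the integral of $\mathsf e$ over a
  slightly larger square. Lemma~\ref{L:average}, applied to truncations of
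  $f_N$, gives $\E f_N\le C\,\E\mathsf e$ for all $N$. Thus $f_\infty$ is
  integrable, and $\E(f_\infty-f_N)\to0$. For small $\eps$ the cycles in
  the statement have more than $N$ triangles. Now apply
  Lemma~\ref{L:average} to $f_\infty-f_N$ and let $N\to\infty$.
\end{proof}

\subsection{A change of coordinates}

Let $\Omega_0$ be the punctured unit disc, and let $K\subset\Omega_0$ be
compact. Let $\varphi$ be a conformal map from a neighborhood of $K$ into
$\Omega_0$, with $\arg\varphi'$ single valued. The neighborhood need not be
simply connected.

\begin{lemma} \label{L:contig}
  Consider events that depend only on the cells meeting $\varphi(K)$, with
  their end-points and planar structure. If their probabilities tend to 0
  for $\cH_\eps$, then they also tend to 0 for the image under $\varphi$ of
  the cells of $G_\eps$.
\end{lemma}

\begin{proof}
  Choose smooth open sets $K\subset O\Subset O'$, where $O'$ is relatively
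  compact in $\Omega_0$ and in the domain of $\varphi$. Finitely many
  maximal segments of $\eta$ in $\overline O$ meet a given compact
  neighborhood of $K$ in $O$. With their parametrizations up to time
  shifts, they are determined by $h^{IG}|_{O'}$ and $h|_O$. For small
  $\eps$, the cells meeting $K$ are determined by these segments and by
  their starting times $t_1,\dots,t_k$ modulo $\eps$.

  The change of coordinates adds a smooth function to each of the two
  fields. For $h^{IG}$ this uses the assumption on $\arg\varphi'$. By
  conformal invariance of the Dirichlet GFF, the Markov property and the
  Cameron--Martin theorem, the law of the transformed fields on
  $\varphi(O')$ is equivalent to that of the fields defining $\cH_\eps$.
  The laws of the two unordered collections of segments are therefore
  equivalent. It remains to show, for both models, that given the segments
  the times $t_i/\eps$ modulo 1 converge in total variation to independent
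  uniform variables.

  For this it is enough that $(t_1,\dots,t_k)$ has a conditional density.
  Condition on $\eta$ as an unparametrized curve. The segments and the time
  0 are separated by $k$ gaps, and during each gap $\eta$ fills a ball in
  $O'\setminus\overline O$. Choose a nonnegative smooth bump function in
  each of these balls. Given the rest of $h$, the coefficients of $h$ along
  the bumps are independent Gaussians, and they do not affect $h|_O$. The
  duration of each gap is a smooth function of its own coefficient, with a
  positive derivative. So the durations have a joint density, and hence so
  do the $t_i$.
\end{proof}

\begin{prop} \label{P:regular}
  Every subsequence of $(G_{1/n})$ has a further subsequence along which,
  a.s., every compact set is contained in an open set where the sequence is
  regular.
\end{prop}

\begin{proof}
  First consider $\Omega_0$. We have already seen (R1), and (R2) holds in
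  probability by Lemma~\ref{L:contig} with $\varphi(z)=z$.

  Replacing $z(v)$ by $\varphi(z(v))$ changes $q_t$ to
  $\varphi'(z_t)q_t+O(d_t^2)$. By \eqref{eq:bessel}, the error contributes
  a vector with squared norm $O(\sum d_t^4)$, which tends to 0. So
  Lemmas~\ref{L:closed} and \ref{L:contig} show that the sum in (R3), with
  $\varphi'$ in place of $(z-w)^{-2}$, tends to 0 in probability. For small
  $c$ we may take
  \[
    \varphi(z)=z-\frac{c}{z-w}, \qquad \varphi'(z)=1+\frac{c}{(z-w)^2}.
  \]
  Subtracting the case $c=0$ gives (R3) in probability. Countably many
  choices of $f,w,K,\delta$ suffice, so along a subsequence everything
  holds a.s.

  Finally, shift time by an integer $T$ and add a constant to $h$. This
  gives the same conclusion in arbitrarily large punctured discs centered
  at $\eta(T)$. Any compact set lies in one of countably many such discs,
  since $\eta(T)\to\infty$.
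\end{proof}

\section{Crossing probabilities in the plane} \label{sec:plane}

From now on we fix a sequence that is regular in $\Omega$, and only the
colors are random. All sets lie in a compact subset of $\Omega$. Radii are
fixed before $n\to\infty$, and estimates are asserted for large $n$. By
(R1), circles and other Jordan curves can be replaced by nearby cycles, and
we do so without comment. We write $\cE(\psi)$ for the sum over edges of
the squared increments of $\psi$. By (R2), an annulus with ratio of radii
$R$ carries a function $\psi$, equal to 0 inside and 1 outside, with
$\cE(\psi)\le CA/\log R$.

\subsection{Basic properties}

\begin{lemma} \label{L:count}
  For $R$ large enough, the number $N$ of interfaces crossing an annulus of
  ratio $R$ satisfies $\E N\le6$ and $\P(N\ge k)\le C2^{-k/2}$.
\end{lemma}

\begin{proof}
  Fix a simple dual path $\pi$ across the annulus. We claim that a black
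  crossing which does not cross $\pi$ has probability at most $C\cE(\psi)$.
  Delete the edges crossed by $\pi$. The boundary walk of the remaining
  graph has four parts: the inner cycle, one side of $\pi$, the outer cycle
  and the other side of $\pi$. Join these to new vertices $a,b,a',b'$
  respectively. Complete to a sphere by adding the cycle $aba'b'$ and the
  edge $aa'$.

  Put $\psi(a)=0$ and $\psi(a')=1$. On triangles that contain neither $b$
  nor $b'$, let $d_{tj}$ be the increments of $\psi$. On a triangle formed
  by $b$ or $b'$ and an old edge, keep the increment on the old edge and
  give minus half of it to each of the other sides. On the remaining
  triangles put $d_{tj}=0$. Suppose that there is a black crossing, that
  $a,a'$ are black and that $b,b'$ are white. By Lemma~\ref{L:rim}(c) some
  black rim contains the edge $aa'$. The rest of this rim crosses the
  annulus, so $|V_P(1)|=1$. The claim follows from \eqref{eq:bessel}.

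  Choose $R$ so that this bound is at most $1/2$. Explore the interface
  from an edge of the outer cycle, and suppose that it crosses the annulus.
  If $N\ge k$, there are at least $(k-2)/2$ disjoint black crossings that
  avoid this interface and the revealed vertices. By the BK inequality this
  has conditional probability at most $2^{-(k-2)/2}$. Summing over the
  starting edge gives
  \[
    \E\big[N1_{\{N\ge k\}}\big]\le 2^{-(k-2)/2}\,\E N .
  \]
  The case $k=4$ gives $\E N\le6$, and the tail bound follows.
\end{proof}

\begin{prop} \label{P:circuit}
  There are $R,c>0$ such that an annulus of ratio $R^3$ contains a black
  circuit around its center with probability at least $c$.
\end{prop}

\begin{proof}
  Split the annulus into three layers of ratio $R$. Form a sphere by
  joining the inner cycle to a new vertex $a$ and the outer cycle to a new
  vertex $a'$. Let $\psi$ go from 0 to 1 across the middle layer, let
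  $d_{tj}$ be its increments, and put $X=\sum_tp_tZ_t$. Then
  $\|X\|^2=\cE(\psi)/4$.

  Each edge appears in $V(1)$ twice with opposite signs, so $V(1)=0$. Since
  $q_t=\overline{p_t}$, this says that $X$ is purely imaginary. Thus
  $f(m)=\langle H(m),X\rangle$ is purely imaginary too. Let $\psi(m)$ be
  the mean of $\psi$ at the ends of $m$. By Proposition~\ref{P:orth} and a
  direct calculation,
  \[
    \sum_j\om^jf(m_j(t)) = \tfrac34\,\overline{p_t}
      = \tfrac{i\sqrt3}{2}\sum_j\om^j\psi(m_j(t)).
  \]
  Three real numbers $x_j$ with $\sum\om^jx_j=0$ are equal, so
  $f-\frac{i\sqrt3}{2}\psi$ is constant.

  Take edges $m$ at $a$ and $m'$ at $a'$, so that
  $|\langle H(m')-H(m),X\rangle|^2=3/4$. Consider the labels that have a
  tag in the middle layer, and whose component contains exactly one of
  $m,m'$. By the Cauchy--Schwarz inequality, their expected number is at
  least $3/\cE(\psi)$. This is at least $26$ for large $R$.

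  Each loop has at most two such labels. If the rim passes through $a$ or
  $a'$, then the loop crosses the first or the third layer. By
  Lemma~\ref{L:count}, these labels have expected number at most $24$. Every
  other rim is a monochromatic circuit around the center. So the number
  $N'$ of loops that give such a circuit has mean at least 1.

  Each of these loops crosses one of a bounded number of small annuli of
  ratio $R$. Lemma~\ref{L:count} gives $\E N'^2\le C$, and hence
  $\P(N'>0)\ge1/C$. The two colors are symmetric.
\end{proof}

There are two standard consequences. Using disjoint annuli, for some
$\theta>0$,
\begin{equation} \label{eq:arm}
  \P(\text{a monochromatic path joins $B(x,r)$ to distance $\delta$})
    \le C(r/\delta)^\theta .
\end{equation}
Also, each fixed topological rectangle has a black crossing with
probability bounded below. Indeed, by the Harris inequality, with positive
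probability every ball of a fine cover is surrounded by a small black
circuit. This rules out a white crossing in the other direction.

\subsection{Rims are simple in the limit}

The next two lemmas are versions of the usual bounds on three arms at a
boundary and on six arms (compare \cite{CN}). They do not need translation
invariance. Let $S$ be a circle of radius $\delta$. Let $x$ range over the
points of a grid, with spacing comparable to $r$, that lie within
$\delta/2$ of its center. Constants may depend on $\delta$.

For a set $O$ of vertices, let $\cA(x,r,O)$ be the event that
\begin{itemize}
\item some interface from $S$ to $B(x,r)$ has no adjacent vertex in $O$, and
\item some monochromatic path from $S$ to $B(x,r)$ has no vertex adjacent
  to that interface.
\end{itemize}

\begin{lemma} \label{L:three}
  For every connected $O$ that meets $S$,
  \[
    \sum_{x:\ B(x,r)\cap O\ne\emptyset}\P(\cA(x,r,O)) \le Cr^\theta .
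  \]
\end{lemma}

\begin{proof}
  Explore the interface from an edge $e$ of $S$ until it reaches $B(x,r)$,
  and suppose that it has not yet been adjacent to $O$. The second path
  uses only unrevealed vertices, so by \eqref{eq:arm} it has conditional
  probability at most $Cr^\theta$.

  We claim that, for a constant $R'$ and with conditional probability at
  least $c$, the interface becomes adjacent to $O$ before it leaves
  $B(x,R'r)$. By Proposition~\ref{P:circuit}, with probability at least $c$
  there are two disjoint circuits around $B(x,r)$ in $B(x,R'r)$, the
  unrevealed vertices being black in one and white in the other. Cut the
  disc along the explored triangles and along a path in $O$ from $S$ to
  $B(x,r)$. The tip of the interface and the end of that path are connected
  inside $B(x,r)$. They split the boundary of the cut disc into two
  intervals, one containing the black side of the interface and the other
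  containing its white side.

  An arc of either circuit that is accessible from the tip therefore has
  both ends in the same interval. To escape, the interface must cross
  nested arcs of both circuits, and these are attached to the same
  interval. One of the two arcs has the color of that side of the
  interface, except at ends lying in $O$. So it can be crossed only next to
  $O$. This proves the claim.

  It follows that $\P(\cA(x,r,O))$ is at most $Cr^\theta$ times the
  expected number of edges $e$ whose interface first becomes adjacent to
  $O$ inside $B(x,R'r)$. Each $e$ is counted for a bounded number of points
  $x$. By Lemma~\ref{L:count}, the expected number of interfaces that come
  this far from $S$ is bounded.
\end{proof}

\begin{lemma} \label{L:six}
  The probability that for some $x$ a rim crosses four times between $S$
  and $B(x,r)$ is at most $Cr^\theta$.
\end{lemma}

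\begin{proof}
  Say that the rim is black. Its crossings cut the annulus into sectors,
  which lie alternately on its left and on its right. A black path joining
  the two sides of a right sector would contain a bypass. So, after
  shrinking the annulus slightly, each right sector contains a white
  crossing. It also contains an interface between this crossing and each
  side of the sector. There are at least two right sectors.

  Let $e,e'$ be the starting edges of the two interfaces in the first one,
  and explore both until they reach $B(x,r)$. An interface in the second
  right sector and the opposite side of that sector are witnesses for
  $\cA(x,R'r,\cdot)$. They use no revealed vertex, and we need only their
  parts outside $B(x,R'r)$.

  Independently of this, with conditional probability at least $c$ there
  are two circuits as in the previous proof. The two tips split the
  boundary of the cut disc into an interval containing both white sides and
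  an interval containing both black sides. As before, neither interface can
  leave $B(x,R'r)$, so they join there.

  Let $O_e$ be the set of vertices adjacent to the whole interface from
  $e$, up to its return to $S$. Since $e'$ is now determined by $e$, the
  probability of four crossings at $x$ is at most
  \[
    C\sum_e \P\big(\text{$O_e$ meets $B(x,R'r)$, and $\cA(x,R'r,O_e)$ has
      witnesses outside $O_e$}\big).
  \]
  Given this interface, the colors outside $O_e$ are independent and fair.
  Sum over $x$ using Lemma~\ref{L:three}, and then over $e$ using
  Lemma~\ref{L:count}.
\end{proof}

\subsection{A scaling limit}

Take colorings whose laws have bounded density with respect to fair
percolation. Let $(\ell_n,C_n)$ be a label of the $n$-th coloring, with
$\ell_n$ in a fixed compact subset of $\Omega$. Suppose that its rim $P_n$
has diameter bounded below. By \eqref{eq:arm}, the $r$-neighborhood of
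$\ell_n$ has expected area at most $Cr^\theta$. By (R2), the same bound
holds for the sum of $d_t^2$ over the triangles in this neighborhood.

We first note that for $g\in C_c^\infty(\Omega)$,
\begin{equation} \label{eq:green}
  V_{P_n}(g)-2i\int_{C_n}\dbar g \to 0 \qquad\text{in probability,}
\end{equation}
where $C_n$ stands for the region to the left of $P_n$. Indeed,
$V_{P_n}(g)$ differs from the integral of $g\,dz$ along the polygon through
the points $z(v)$ by $O(\sum d_t^2)$, summed over the tags. By Green's
formula, that integral is $2i$ times the integral of $\dbar g$ against the
winding number of the polygon. Away from $P_n$ this is the winding number
of $P_n$. Near $P_n$ it is bounded by the number of straight triangles
covering the point, so its integral there is again $O(\sum d_t^2)$.

The next proposition is the main step. It says that $Q$ is proportional to
$V$ along any one large rim.

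\begin{prop} \label{P:rigid}
  Let $g,g'\in C_c^\infty(\Omega)$. Let $P'_n$ and $P''_n$ be arcs of
  $P_n$, whose end-points stay at distance bounded below from $\supp g$ and
  from $\supp g'$ respectively. Then
  \[
    Q_{P_n'}(g)\,V_{P_n''}(g') - V_{P_n'}(g)\,Q_{P_n''}(g') \to 0
    \qquad\text{in probability.}
  \]
\end{prop}

\begin{proof}
  By \eqref{eq:arm} and the BK inequality, for each $\delta$ the number of
  arcs of diameter $\delta$ needed to cover $P_n$ is tight. So the $P_n$
  are tight as curves \cite{AB}. By \eqref{eq:bessel}, the functionals
  $Q_{P_n}$ and $V_{P_n}$ have bounded second moments in the Sobolev space
  $H^{-2}$, so they are tight in $H^{-3}$.

  Pass to a subsequence and a coupling in which, a.s., $P_n\to P$ uniformly
  together with the two arcs, $\ell_n\to\ell$ in the Hausdorff metric, and
  the functionals converge to distributions $Q,V$ supported on $P$. By
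  Lemma~\ref{L:six}, $P$ is a Jordan curve. Its $r$-neighborhood $P^r$ has
  expected area at most $Cr^\theta$, and $\ell$ has area 0. Let $J$ be the
  interior of $P$. By \eqref{eq:green}, $V$ is a nonzero multiple of
  $\dbar 1_J$. By \eqref{eq:bessel} and (R2),
  \begin{equation} \label{eq:L2}
    \E|Q(f)|^2\le C\|f\|_{L^2}^2 \qquad\text{for } f\in C_c^\infty(\Omega).
  \end{equation}

  The Cauchy transform $k(w)=Q\big((z-w)^{-1}\big)$ is holomorphic off $P$,
  with derivative $Q\big((z-w)^{-2}\big)$. By (R3) the derivative vanishes
  at each $w\notin\ell$ in a countable dense subset of $\Omega$. Since
  $\ell$ is closed and has area 0, these points are still dense. Thus $k$
  is locally constant off $P$. It vanishes at infinity, so $k=b1_J$ for
  some random $b$.

  It remains to rule out a part of the transform concentrated on $P$. Let
  $k^r$ be defined using the convolution of $1/z$ with a radial mollifier
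  of radius $r$. Then $k^r=b1_J$ outside $P^r$. By \eqref{eq:L2},
  $\E|k^r(w)|^2\le C\log(1/r)$, and so
  \[
    \E\int_{P^r}|k^r| \le C\big(r^\theta\log(1/r)\big)^{1/2}\to0 .
  \]
  Hence $k^r\to b1_J$ in $L^1$, in probability. On the other hand,
  $\dbar k^r\to-\pi Q$. Therefore $Q=aV$ for some random constant $a$.

  Finally, let $P'$ be the limit of $P'_n$. As $P$ is simple, the sets
  $P'\cap\supp g$ and $(P\setminus P')\cap\supp g$ are disjoint and
  compact. Take a smooth $\chi$ equal to 1 near the first and to 0 near the
  second. Then $Q_{P'_n}(g)=Q_{P_n}(\chi g)$ for large $n$, and the same
  holds for $V$. So $Q_{P'_n}(g)-aV_{P'_n}(g)\to0$. This also holds for
  $P''_n$, with the same $a$.
\end{proof}

\section{Crossing probabilities in a disc} \label{sec:disc}

\subsection{Basic properties}

Let $D$ be a marked Jordan domain with $\overline D\subset\Omega$. Say that
marked discs $M_n$ \emph{approximate} $D$ if each arc of $M_n$ lies within
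distance $o(1)$ of the corresponding arc of $D$, and each compact subset of
$D$ eventually lies in $M_n$. This is weaker than $M_n\to D$.

We turn $M_n$ into a sphere as follows. Delete the parts cut off by chords
that join two vertices of the same arc; these lie near the boundary.
Contract each arc to a vertex, and collapse the resulting faces of degree
two. The edges $e_j$ then bound an outer triangle $s$, and we index its
sides so that $m_j(s)=e_j$, relabeling if necessary. Give the three new
vertices fair colors.

With probability $1/4$, the vertex $A_j$ differs in color from the other
two. We may then take $A_j$ to be white. In this case $s$ is a tag with
uncrossed side $e_j$. A loop cannot cross a black cycle, so the
corresponding component $C$ consists of the edges lying between $e_j$ and
$P_j$, inclusive. If $P_j\ne e_j$ then its rim is $P_j\cup e_j$. In either
case, the third vertices of the triangles beyond $P_j$ are joined to $A_j$
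by white paths. For any vector $Y$,
\begin{equation} \label{eq:pair}
  \langle Y,Z_s\rangle = \frac14\sum_j\om^{-j}\,\E\,Y_{P_j},
\end{equation}
where $Y_{P_j}$ is the coordinate of $Y$ at this label.

\begin{lemma} \label{L:limit}
  If $M_n$ approximate $D$, then along a subsequence $F_j^{M_n}$ converges
  locally uniformly in $D$ to a function $f_j$ that is continuous on
  $\overline D$. We have $\sum_jf_j=1$, and $f_j=0$ on the arc opposite to
  $u_j$. If $M_n\to D$, the convergence is uniform.
\end{lemma}

\begin{proof}
  Let $v,v'$ be joined by a path in $M_n$ of diameter at most $r$. The
  events that define $F_j(v)$ and $F_j(v')$ differ only if $P_j$ meets this
  path. Then either $P_j$ has diameter at least $\sqrt r$, or it is close
  to $u_j$ and a white path joins its neighborhood to $A_j$. By
  \eqref{eq:arm}, this has probability at most $Cr^{\theta/2}$. A Jordan
  domain is uniformly locally connected, so we get the convergence and the
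  continuity. The boundary values follow since $F_j=0$ on $A_j$. If
  $M_n\to D$, the $M_n$ are also uniformly locally connected as
  $n\to\infty$, and the convergence is uniform.

  For the sum we use the representation of Khristoforov and Smirnov
  \cite{KS}. Take a uniform subgraph of the dual that is odd at $s$ and at
  a point of an inner edge $m$. With probability $1/4$, $s$ has degree 3.
  The path from $m$ then arrives through exactly one side $e_j$, and the
  other two sides are joined by a loop. Move the defect from $s$ onto
  $e_j$. By \eqref{eq:defects}, this case has probability
  $\frac14\P(\text{$m$ lies between $e_j$ and $P_j$})$. So these three
  probabilities sum to 1, and they have the same limits as the $F_j$.
\end{proof}

\subsection{An auxiliary problem}

Proposition~\ref{P:rigid} is about closed rims in the plane, while $P_j$
ends on the boundary of a disc. To use it, we first consider discs whose
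arcs are percolation paths, so that $P_j$ is part of a closed rim. To
control the random constant $a$, we route this rim through a second,
independent disc.

\begin{prop} \label{P:aux}
  Let $\kappa_n\to0$, and choose a side of each arc of $D$, either inside
  or outside. Along a subsequence there are marked discs $\tM_n$
  approximating $D$, with $F_j^{\tM_n}\to F_j^D$ locally uniformly. Outside
  vanishing neighborhoods of the corners, each arc of $\tM_n$ lies on the
  chosen side, at distance more than $\kappa_n$ from $\partial D$.
\end{prop}

\begin{proof}
  \emph{The discs.} Fix a small $\delta$, and call $B(u_k,\delta)$ the
  corner balls. Using the Schoenflies theorem, choose three disjoint closed
  topological rectangles, or tubes. Each runs along one arc of $D$ on the
  chosen side, at a positive distance less than $\delta$, and has its ends
  well inside two corner balls.

  Prescribe a color for each tube, condition on a lengthwise crossing of
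  that color, and explore from the outer side to find the outermost such
  crossing $\Gamma_k$. The law of the three paths does not depend on the
  prescribed colors, and the vertices on their inner sides are unrevealed.
  Join the paths inside the corner balls to get a marked disc $\tM$, with
  $\Gamma_k$ contained in its arc $A_k$. Color the inner vertices of $\tM$
  as in the plane, except in the corner balls, where we use fresh coins.

  Do the same for a second marked domain $D'$, whose closure lies in
  $\Omega\setminus\overline D$. This gives an independent disc $\tM'$, with
  paths $\Gamma'_k$ and $P'_k$.

  \medskip\noindent
  \emph{A common rim.} Fix $j$. Prescribe $\Gamma_j$ and $\Gamma'_0$ to be
  white, and the other four paths to be black. Choose a band in $\Omega$,
  outside both domains, from the arc $A_j$ of $D$ to the arc $A_0$ of $D'$.
  Its union with the two domains is a topological disc. Along the band take
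  three disjoint corridors: one along each long side, and one between them.
  The outer two connect the black tubes of $D$ to those of $D'$, and the
  middle one connects the white tubes. At each end, a corridor enters the
  domain through the gap between two tubes in a corner ball. It then
  crosses its own tube from the inner side to the outer side, and it meets
  the discs only in the corner balls.

  Condition on each corridor having a crossing whose unrevealed vertices
  have the appropriate color. This has conditional probability at least
  $c(\delta)$, and it does not affect the law of the two colored discs. The
  coloring of the plane now has bounded density. In it, $\Gamma_j$ is
  joined to $\Gamma_0'$ by a white path, and the black paths are joined in
  pairs on the two sides of the band.

  Let $\mathcal S$ be the event that, in either disc, no monochromatic path
  of inner vertices crosses an annulus about a corner with radii
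  $\delta,\delta^{1/2}$ or with radii $\delta^{1/2},\delta^{1/4}$. By
  \eqref{eq:arm}, $\P(\mathcal S)\to1$ as $\delta\to0$. Let
  $g\in C_c^\infty(D)$ and $g'\in C_c^\infty(D')$, let $\delta$ be small,
  and put
  \[
    \Delta = Q_{P_j}(g)\,V_{P'_0}(g') - V_{P_j}(g)\,Q_{P'_0}(g').
  \]
  If $\Delta\ne0$, then $P_j$ and $P_0'$ reach the supports of $g$ and
  $g'$. On $\mathcal S$ they then stay at distance $\delta^{1/2}$ from the
  corners, and the white paths from their tags to $\Gamma_j$ and
  $\Gamma'_0$ avoid the corner balls. All these paths therefore keep their
  colors in the plane.

  Now $P_j$ and $P'_0$ lie on a simple black cycle, which is closed up
  along the two sides of the band. The third vertices of their tags lie in
  one white cluster inside this cycle. By Lemma~\ref{L:rim}(c), apart from
  their end edges they are two arcs of one rim, and its loop lies inside
  the cycle. Proposition~\ref{P:rigid} gives
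  $\Delta 1_{\mathcal S}\to0$ in probability.

  \medskip\noindent
  \emph{A deterministic ratio.} Let $\delta=\delta_n\to0$ so slowly that
  the tubes are at distance more than $\kappa_n$ from $\partial D$, and
  that $\Delta\to0$ in probability for each $j$ and for all $g,g'$ in
  countable dense families. The joint law of the two colored discs is the
  same for all $j$. By Fubini's theorem we can fix realizations
  $\tM_n,\tM_n'$ for which this convergence holds over the colors alone.
  Pass to a subsequence with limits $f_j,f_j'$ as in Lemma~\ref{L:limit}.

  The proof of \eqref{eq:green} applies to $P_j$ as well. Since
  \eqref{eq:bessel} bounds the second moments of $V_{P_j}(g)$ and
  $Q_{P_j}(g)$,
  \begin{equation} \label{eq:mean}
    \E\,V_{P_j}(g)\to 2i\int f_j\,\dbar g ,
  \end{equation}
  and similarly in $D'$. The function $f'_0$ is real and not constant, so
  the limit in $D'$ is nonzero for some $g'$. For this $g'$,
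  $|V_{P_0'}(g')|$ is bounded below with probability bounded below. By
  Fubini's theorem again, we can fix colorings of $\tM'_n$ with this
  property for which $\Delta\to0$ in probability, for all $j$ and $g$.
  Normalize the pair $(V_{P_0'}(g'),Q_{P_0'}(g'))$ and pass to a further
  subsequence. We get deterministic $(\alpha,\beta)\ne(0,0)$ such that
  \begin{equation} \label{eq:ratio}
    \E\,\big|\alpha\,Q_{P_j}(g)-\beta\,V_{P_j}(g)\big|\to0
    \qquad\text{for all $j$ and $g$.}
  \end{equation}

  \medskip\noindent
  \emph{Holomorphy.} Both $V(g)-Q(g)$ and $\overline{Q(g)}$ are linear
  combinations of the $Z_t$ with $t\ne s$. By Proposition~\ref{P:orth} they
  are orthogonal to $Z_s$. Let $\Phi=\sum_j\om^{-j}f_j$. Combining
  \eqref{eq:pair}, \eqref{eq:mean} and \eqref{eq:ratio} gives
  \[
    (\alpha-\beta)\int\Phi\,\dbar g=0, \qquad
    \bar\beta\int\Phi\,\partial\bar g=0 .
  \]
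  One of the two coefficients is nonzero, so $\Phi$ is holomorphic or
  anti-holomorphic in $D$.

  By Lemma~\ref{L:limit}, $\Phi$ maps $\overline D$ continuously into the
  triangle with corners $\om^{-j}$, and maps each arc into the
  corresponding side. Its boundary values thus wind once around each
  interior point of the triangle. By the argument principle, $\Phi$ is a
  conformal or anti-conformal bijection onto the triangle. In either case
  its barycentric coordinates are $f_j=F_j^D$.
\end{proof}

\subsection{General discs} \label{ssec:general}

It remains to compare a given disc with the auxiliary ones. The comparison
is a variant of the usual one for Jordan domains \cite{BR}.

\begin{thm} \label{T:regular}
  For any sequence that is regular in $\Omega$, if $M_n\to D$ and
  $\overline D\subset\Omega$, then $F_j^{M_n}\to F_j^D$ uniformly.
\end{thm}

\begin{proof}
  Let $(f_j)$ be a subsequential limit as in Lemma~\ref{L:limit}. Since
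  $\sum f_j=\sum F^D_j=1$, it is enough to show that $f_j\le F_j^D$ in $D$
  for each $j$.

  Fix $j$, and let $\kappa_n$ be the uniform distance between the
  boundaries of $M_n$ and $D$. Take $\tM_n$ from Proposition~\ref{P:aux},
  with the arc $A_j$ outside $D$ and the other two arcs inside. Use the
  same colors at the common inner vertices of the two discs. Let $v$ tend
  to a point of $D$, and suppose that in $M_n$ it lies between $e_j$ and
  $P_j$. Then $P_j$ has diameter bounded below. By \eqref{eq:arm}, outside
  an event of small probability it stays at a fixed distance from the
  corners.

  Let $\delta$ be much smaller than this distance. Suppose that $P_j$
  passes within $r$ of one of the two arcs that it joins, at a point where
  both its past and its future have diameter at least $10\delta$. Then it
  crosses twice between a circle $S$ of radius $\delta$ and a ball of
  radius comparable to $r$ that meets $O=\partial M_n$. We may take $S$
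  from a fixed finite family of circles that stay away from $A_j$.

  On the right of the first crossing, no black path in this annulus reaches
  $O$ or the other crossing. Such a path would give a bypass, because the
  two contracted arcs are vertices of the rim. So an interface that is
  adjacent neither to $O$ nor to the other crossing runs along the right of
  the first crossing. This is the event of Lemma~\ref{L:three}, whose
  probability tends to 0 with $r$.

  Thus, with high probability, $P_j$ comes close to these two arcs only in
  an initial and a final piece of small diameter. The rest of it contains a
  black path in $\tM_n$ between the corresponding arcs. This path cannot
  meet the arc $A_j$ of $\tM_n$, which lies outside $M_n$. It differs from
  $P_j$ only near the boundary, so $v$ is on the same side of it. Hence
  $F_j^{M_n}(v)\le F_j^{\tM_n}(v)+o(1)$, and $f_j\le F^D_j$.
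\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
  Every subsequence has a further subsequence along which, a.s.,
  $M_n\to D$ and the conclusion of Proposition~\ref{P:regular} holds. For
  each such realization of the maps, Theorem~\ref{T:regular} applies.
\end{proof}

\end{document}
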